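\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Qbar}{\bar{\Q}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\newcommand{\bfa}{{\mathbf a}}
\newcommand{\bfb}{{\mathbf b}}
\newcommand{\bfk}{{\mathbf k}}
\newcommand{\bfl}{{\mathbf l}}
\newcommand{\bfn}{{\mathbf n}}
\newcommand{\bfu}{{\mathbf u}}
\newcommand{\bfv}{{\mathbf v}}
\newcommand{\bfw}{{\mathbf w}}
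\newcommand{\bfx}{{\mathbf x}}
\newcommand{\bfy}{{\mathbf y}}
\newcommand{\bfz}{{\mathbf z}}

\begin{document}
\title[The P\'olya-Carlson theorem in several variables]{Natural domains, rationality, and height: the P\'olya-Carlson theorem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all possible domains of existence of a power series in $m$ variables that has integer coefficients and converges in the unit polydisc. The complete analytic continuation of such a series is always single-valued. Its domain is a Reinhardt domain, defined by a convex cone in the coordinates $\log|x_i|$, with a locally finite family of hypersurfaces
$$x_1^{n_1}\cdots x_m^{n_m}=\zeta$$
removed, where each $\zeta$ is a root of unity. Either the series is rational, or the whole boundary of the Reinhardt domain is a natural boundary. Conversely, every such domain whose family of hypersurfaces is Galois stable occurs. No differential equation is assumed, and the structure theorem holds over number fields under the height conditions of Bell, Chen, Nguyen, and Zannier.
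\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with how far a multivariate power series with coefficients of small height can be continued analytically. We write $\N=\{1,2,\ldots\}$ and $\N_0=\N\cup\{0\}$, and $\T$ is the unit circle. For $\bfx=(x_1,\ldots,x_m)$ and $\bfn\in\Z^m$ we put $\bfx^{\bfn}=x_1^{n_1}\cdots x_m^{n_m}$ and $\Vert\bfn\Vert=|n_1|+\cdots+|n_m|$. The absolute logarithmic Weil height of an algebraic number $a$ is $h(a)$, and its denominator is $\den(a)$. Number fields are taken to be subfields of $\C$.

In one variable the answer is the theorem of P\'olya and Carlson \cite{Pol,Car}. A series in $\Z[[x]]$ that converges in the unit disc is either a rational function with poles at roots of unity, or it cannot be continued beyond the disc at all.

In several variables the dichotomy fails in this form: an irrational series such as $\sum_n x^ny^{n!}$ continues far beyond the unit polydisc. The multivariate theorems that we know of are therefore criteria for rationality. Those of Straube \cite{Str} and Yu \cite{Yu} assume enough analytic continuation at the torus $\T^m$. Those of Bell and Chen \cite{BC}, Bell, Nguyen, and Zannier \cite{BNZ}, and Bell, Chen, Nguyen, and Zannier \cite{BCNZ} assume that the series is D-finite. These criteria leave open the other half of the dichotomy, namely where the natural boundary of an irrational series lies and which singularities can occur before it is reached. We answer both questions.

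A domain $Y\subseteq\C^m$ containing $0$ is the \emph{natural domain} of a convergent power series $F$ if $F$ extends holomorphically to $Y$ and every path from $0$ along which $F$ can be continued stays in $Y$. A general power series has no natural domain in this sense, since its continuation is multivalued. A \emph{torsion hypersurface} is a set $\{\bfx^{\bfn}=\zeta\}$ where $\bfn\in\Z^m$ is primitive and $\zeta$ is a root of unity. For an open convex cone $\Omega\subseteq\R^m$ containing the negative orthant $\R_{<0}^m$, put
$$D_\Omega=\bigcup_{\bfu\in\Omega}\{\bfx\in\C^m:\ |x_1|<e^{u_1},\ldots,|x_m|<e^{u_m}\}.$$
This Reinhardt domain is the unit polydisc when $\Omega=\R_{<0}^m$, and it is $\C^m$ when $\Omega=\R^m$. We call $(\Omega,Z)$ an \emph{admissible pair} if $\Omega$ is such a cone and $Z$ is a family of torsion hypersurfaces $\{\bfx^{\bfn}=\zeta\}$ with $\bfn\in\N_0^m$, each meeting $D_\Omega$, that is locally finite in $D_\Omega$. The family may be empty, and we use the same letter for its union.

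\begin{theorem}\label{thm:main}
Let $K$ be a number field and let $F(\bfx)=\sum_{\bfn\in\N_0^m}f(\bfn)\bfx^{\bfn}\in K[[\bfx]]$. Put
$$h_N=\max\{h(f(\bfn)):\ \Vert\bfn\Vert\leq N\}\quad\text{and}\quad d_N=\lcm\{\den(f(\bfn)):\ \Vert\bfn\Vert\leq N\}.$$
If $h_N=o(N)$ and $\log d_N=o(N)$, then there is an admissible pair $(\Omega,Z)$ with the following properties:
\begin{itemize}
\item[(a)] $D_\Omega\setminus Z$ is the natural domain of $F$;
\item[(b)] either $\Omega=\R^m$ and $F$ is rational, or the natural boundary $\partial D_\Omega$ contains $\T^m$;
\item[(c)] $Z$ is stable under $\operatorname{Gal}(\Qbar/K)$;
\item[(d)] if $|f(\bfn)|\ll(1+\Vert\bfn\Vert)^{\alpha}$ for some $\alpha\geq0$, then $F$ is meromorphic on $D_\Omega$, with poles of order at most $\alpha+1$.
\end{itemize}
\end{theorem}

For $F\in\Z[[\bfx]]$ the hypotheses say exactly that $F$ converges in the open unit polydisc. When $m=1$ the only cones are $\R_{<0}$ and $\R$, and we recover the P\'olya-Carlson theorem. Our second result shows that there is no further restriction on the domain.

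\begin{theorem}\label{thm:converse}
Let $(\Omega,Z)$ be an admissible pair such that $Z$ is stable under $\operatorname{Gal}(\Qbar/\Q)$. Then $D_\Omega\setminus Z$ is the natural domain of some $F\in\Z[[\bfx]]$.
\end{theorem}

\begin{remark}
The features of Theorem~\ref{thm:main} are already visible for $m=2$. The partition function $\prod_{j\geq1}(1-xy^j)^{-1}$ lives on $\{|y|<1\}$ and has infinitely many polar hypersurfaces. The series $\sum_{k}x^{k^2}(1-y)^{-k}$ lives on $\{|x|<1\}$ and has an essential singularity along $y=1$. For irrational $\omega>0$, the Hecke-Mahler series $\sum_{k\geq1}\sum_{1\leq l\leq k\omega}x^ky^l$ continues through a pole along $x=1$ to the domain $\{|x||y|^{\omega}<1\}$.

Neither condition $o(N)$ can be relaxed to a bound $\epsilon N$ with a fixed $\epsilon>0$. This is shown by the multivalued functions $(1-4x^k)^{-1/2}$ and, as in \cite{BCNZ}, $\log(1+x^k)$ for large $k$.
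\end{remark}

Theorem~\ref{thm:main} yields a rationality criterion in which the path of continuation is arbitrary.

\begin{corollary}\label{cor:rational}
Let $F$ be as in Theorem~\ref{thm:main}, and assume one of the following:
\begin{itemize}
\item[(i)] $F$ can be continued along some path to a point $\bfa$ with $|a_i|\geq1$ for all $i$;
\item[(ii)] $\sum_{j=0}^LP_j(\bfx)\theta^jF=0$, where $\theta=\sum_i x_i\partial/\partial x_i$ and the $P_j$ are entire functions with $P_L\neq0$.
\end{itemize}
Then $F$ is rational, and its denominator is a product of factors $1-\zeta\bfx^{\bfn}$ with $\zeta$ a root of unity.
\end{corollary}

A D-finite series satisfies (ii) with polynomial coefficients, so the main theorem of \cite{BCNZ} is a special case. In the opposite direction, we obtain a natural boundary from the shape of the domain of convergence alone, with no gap condition. By Lemma~\ref{lem:cone} below, this domain is $D_C$ for an open convex cone $C$.

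\begin{corollary}\label{cor:round}
Let $F$ be as in Theorem~\ref{thm:main}, with domain of convergence $D_C$. If $\partial C$ contains no nonempty open piece of a rational hyperplane, then $D_C$ is the natural domain of $F$.
\end{corollary}

For instance, this applies whenever the limit directions of the exponents occurring in $F$ fill a circular cone in $\R^3$.

The heart of the proof is a local statement, Proposition~\ref{prop:local}: if a Laurent series of small height continues across one point of a torus $\{|x_i|=e^{u_i}\}$, then it continues across the whole torus, away from finitely many torsion hypersurfaces. The case $\bfu=0$ is a rationality criterion of the kind found in \cite{Str,Yu}. For other $\bfu$ we must prove that infinitely many coefficient series are rational, with sublinear bounds for their pole orders. In place of Hankel determinants we use the powers of one auxiliary polynomial, which is small off an open subset of a torus. Constructing such polynomials by Minkowski's theorem is an idea of Hilbert \cite{Hil} and Fekete \cite{Fek}, and their use as multipliers in one variable goes back to Szeg\H{o} \cite{Sze}. We also use the description of rational series of small height in \cite{BCNZ}. Tubes over convex sets play a similar role for the multivariate Euler products studied by Bhowmik, Essouabri, and Lichtin \cite{BEL}.

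The paper is organized as follows. In \S\ref{sec:prelim} we fix notation, state the results that we quote, and deduce the corollaries. Theorem~\ref{thm:main} is proved in \S\ref{sec:main} and Theorem~\ref{thm:converse} in \S\ref{sec:converse}.

\section{Preliminary results and proofs of the corollaries}\label{sec:prelim}

We write $|\bfz|$ for the maximum norm of a real or complex vector, and balls are open balls for this norm. Products and exponentials of vectors are taken coordinatewise. For $\bfx\in(\C^*)^m$ put $\Log\bfx=(\log|x_1|,\ldots,\log|x_m|)$, and for $U\subseteq\R^m$ put $\cT(U)=\Log^{-1}(U)$. Thus $\cT(\bfu)=e^{\bfu}\T^m$ for a point $\bfu$.

The \emph{wall} of a torsion hypersurface $H=\{\bfx^{\bfn}=\zeta\}$ is the hyperplane $\{\bfu:\langle\bfn,\bfu\rangle=0\}$. The hypersurface meets $\cT(U)$ if and only if its wall meets $U$. If $U$ is open and convex then $H\cap\cT(U)$ is smooth and connected, because a monomial change of variables in $\operatorname{GL}_m(\Z)$ takes $H$ to $\{x_1=\zeta\}$.

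A Laurent series $G=\sum_{\bfn\in\Z^m}g(\bfn)\bfx^{\bfn}$ is called \emph{small} if its coefficients lie in $K$, and the $g(\bfn)$ with $\Vert\bfn\Vert\leq N$ have all conjugates and a common denominator bounded by $e^{o(N)}$. This is equivalent to the two conditions in Theorem~\ref{thm:main}, and it is invariant under monomial changes of variables. Let $C(G)$ be the interior of the set of $\bfu\in\R^m$ for which $\sum|g(\bfn)|e^{\langle\bfn,\bfu\rangle}$ converges.

\begin{lemma}\label{lem:cone}
Let $G$ be small. Then $\bfu\in C(G)$ if and only if there is $\epsilon>0$ such that $\langle\bfn,\bfu\rangle\leq-\epsilon\Vert\bfn\Vert$ for all but finitely many $\bfn$ with $g(\bfn)\neq0$. In particular, $C(G)$ is an open convex cone.
\end{lemma}
\begin{proof}
Taking norms shows that the nonzero coefficients satisfy $\log|g(\bfn)|=o(\Vert\bfn\Vert)$. On the other hand, $\bfu\in C(G)$ if and only if $|g(\bfn)|e^{\langle\bfn,\bfu\rangle+\epsilon\Vert\bfn\Vert}$ is bounded for some $\epsilon>0$.
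\end{proof}

We need two classical facts from several complex variables, both of which are in \cite[Section~3.4]{JP}. The first is due to Hartogs. The second is the theorem of Grauert and Remmert that removing a hypersurface from an envelope of holomorphy commutes with forming the envelope \cite[Theorem~3.4.7]{JP}. We state it for $\cT(U)$, whose envelope is $\cT(\conv U)$.

\begin{theorem}\label{thm:scv}\leavevmode
\begin{itemize}
\item[(a)] Suppose a function is holomorphic on $Y\setminus Z$, where $Z$ is an analytic hypersurface in a domain $Y\subseteq\C^m$. Then the points of $Z$ at which it has no holomorphic extension form a union of irreducible components of $Z$.
\item[(b)] Let $U\subseteq\R^m$ be open and connected, and let $P$ be a nonzero Laurent polynomial. Every holomorphic function on $\cT(U)\setminus\{P=0\}$ extends holomorphically to $\cT(\conv U)\setminus\{P=0\}$.
\end{itemize}
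\end{theorem}

We also need the following result on rational functions.

\begin{theorem}[{\cite[Theorem~3.7]{BCNZ}}]\label{thm:den}
If a series in $\Qbar[[\bfx]]$ represents a rational function and satisfies $h_N=o(N)$, then each irreducible factor of its denominator is a constant multiple of some $1-\zeta\bfx^{\bfn}$, with $\zeta$ a root of unity and $\bfn\in\N_0^m\setminus\{0\}$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:rational} assuming Theorem~\ref{thm:main}]
Under (i) we have $\bfa\in D_\Omega$, so $\Omega$ contains a vector $\bfu$ with positive coordinates. It also contains $-\bfu$, hence $0$, and so $\Omega=\R^m$. Thus $F$ is rational with polar set $Z$.

Under (ii), choose $\bfa\in\T^m$ with $P_L(\bfa)\neq0$. The function $F(t\bfx)$ satisfies the linear differential equation
$$\sum_{j=0}^LP_j(t\bfx)\left(t\frac{\partial}{\partial t}\right)^jF(t\bfx)=0,$$
which depends holomorphically on the parameter $\bfx$. Join a small $t_0>0$ to $1$ by a path that avoids $0$ and the zeros of $P_L(t\bfa)$. Then $F(t\bfx)$ continues along this path, holomorphically in $\bfx$ near $\bfa$. The map $(t,x_2,\ldots,x_m)\mapsto t(a_1,x_2,\ldots,x_m)$ is locally biholomorphic for $t\neq0$, so (i) holds.
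\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:round} assuming Theorem~\ref{thm:main}]
We have $D_C\subseteq D_\Omega\setminus Z$, so $C$ lies in a component $C_1$ of the complement in $\Omega$ of the walls of $Z$. As $F$ is holomorphic on the connected Reinhardt domain $\cT(C_1)$, its series converges there, and $C=C_1$. The walls are locally finite in $\Omega$. If $Z$ were nonempty, a generic segment in $\Omega$ from $C$ to the far side of a wall would leave $C$ at a point lying on exactly one wall. Near that point $\partial C$ would coincide with the wall, contrary to our assumption. Hence $Z$ is empty and $C=\Omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

A \emph{box} over $\bfu\in\R^m$ is a set $e^BV=\{e^{\bfu'}\omega:\ \bfu'\in B,\ \omega\in V\}$, where $B$ is a ball centred at $\bfu$ and $V\subseteq\T^m$ is open. Let $C$ be a nonempty open convex cone, let $G$ be holomorphic on $\cT(C)$, and let $\bfu\in\overline C$. We say that $G$ \emph{extends across} $\bfa\in\cT(\bfu)$ if there is a holomorphic function, on a box over $\bfu$ containing $\bfa$, that agrees with $G$ on the part of the box in $\cT(C)$.

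Every component of the intersection of two boxes over $\bfu$ meets $\cT(C)$, so two such extensions agree where both are defined. Consequently, if $G$ extends across each point of a compact subset of $\cT(\bfu)$, then it extends to a single box containing that subset.

Our first lemma is a form of the propagation of extendability along complex curves in a boundary (compare \cite{HT}). It uses no arithmetic.

\begin{lemma}\label{lem:flow}
If $G$ extends across $\bfa\in\cT(\bfu)$, then $G$ extends across $\bfa e^{s\bfu}$ for every $s\in\C$ with $\re s>-1$.
\end{lemma}
\begin{proof}
The map $s(\tau)=2\tau/(1-\tau)$ sends the unit disc onto $\{\re s>-1\}$. Since $\overline C+C=C$, the function
$$\Psi(\tau,\bfz)=G(\bfa e^{s(\tau)\bfu+\bfz})=\sum_{j\geq0}\psi_j(\bfz)\tau^j$$
is holomorphic for $|\tau|<1$ and $\re\bfz\in C$. By hypothesis it extends to a neighbourhood of $(0,0)$. So the $\psi_j$ are holomorphic on a fixed ball about $0$, on which the plurisubharmonic functions $j^{-1}\log|\psi_j|$, $j\geq1$, are uniformly bounded above.

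Let $\varphi$ be the upper semicontinuous regularization of their upper limit. It is plurisubharmonic or identically $-\infty$, and $\varphi\leq0$ on the open set where $\re\bfz\in C$. Fix $\bfb\in C$ and apply the sub-mean value inequality to $\lambda\mapsto\varphi(\lambda\bfb)$ on small circles about $0$. On half of each circle the function is at most $0$. Upper semicontinuity then gives $\varphi(0)\leq\varphi(0)/2$, so $\varphi(0)\leq0$.

By upper semicontinuity and Hartogs' lemma, for every $\epsilon>0$ we have $|\psi_j|\leq e^{\epsilon j}$ on some ball about $0$ for all large $j$. For each fixed $|\tau|<1$, the series for $\Psi(\tau,\bfz)$ therefore defines a holomorphic function of $\bfz$ on a ball about $0$. This function equals $G(\bfa e^{s(\tau)\bfu}e^{\bfz})$ when $\re\bfz\in C$. By the identity theorem it does so on the convex subset of the ball where $(1+\re s(\tau))\bfu+\re\bfz\in C$.
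\end{proof}

Next we construct the auxiliary polynomial. Put $K'=K(\sqrt{-1})$.

\begin{lemma}\label{lem:Q}
Let $r\in\N$ and let $V_0\subseteq\T^r$ be open and nonempty. There is a nonzero $Q\in\mathcal O_{K'}[y_1,\ldots,y_r]$ such that:
\begin{itemize}
\item[(a)] $|Q|\leq1/4$ on $\T^r\setminus V_0$;
\item[(b)] $|\sigma(Q)|\leq1$ on $\T^r$ for each embedding $\sigma:K'\to\C$ other than the identity and complex conjugation.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the complex polynomials of degree less than $2n$ in each variable. They form a space of dimension $D=(2n)^r$. We give it the Euclidean norm $\Vert P\Vert_2$ of the coefficient vector, so that $|P|\leq\sqrt D\Vert P\Vert_2$ on $\T^r$.

Pick $\omega\in V_0$ and put $\psi=\prod_i(1+y_i/\omega_i)/2$. There is $\rho\in(0,1)$ such that $|\psi|\leq\rho^2$ on $\T^r\setminus V_0$, and there is a product $I$ of closed arcs around $\omega$ on which $|\psi|\geq\rho$. The Bernstein-Walsh inequality, applied in each variable, gives $M>1$ such that $\sup_{\T^r}|S|\leq M^{\ell}\sup_I|S|$ whenever $S$ has degree less than $\ell$ in each variable. Fix $\gamma\in(0,1)$ with $M^\gamma\rho=e^{-c}<1$ and take $\ell=\lfloor\gamma n\rfloor$. The polynomials $P=\psi^nS$ form a subspace $W$ of dimension $\ell^r$, and they satisfy
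$$\sup_{\T^r\setminus V_0}|P|\leq\rho^{2n}M^\ell\sup_I|S|\leq\rho^nM^\ell\sup_I|P|\leq e^{-cn}\sqrt D\Vert P\Vert_2.$$
So the symmetric convex set defined by (a) contains the product of the Euclidean ball of radius $e^{cn}/(8\sqrt D)$ in $W$ and the one of radius $1/(8\sqrt D)$ in $W^\perp$. At each other archimedean place of $K'$, the set defined by (b) contains the Euclidean ball of radius $1/\sqrt D$. All these places are complex. The product of these sets in $(K'\otimes_\Q\R)^D$ thus has volume at least $\exp(2cn\ell^r-O(D\log D))$, whereas $\mathcal O_{K'}^D$ has covolume $e^{O(D)}$. Since $n\ell^r\gg nD$, Minkowski's theorem provides $Q$ when $n$ is large.
\end{proof}

From here through Lemma~\ref{lem:growth} we work in the following setting:
\begin{itemize}
\item[$(\ast)$] $G$ is a small Laurent series with $C=C(G)$ nonempty, $\bfu_0\in\overline C$, and $G$ extends across some point of $\cT(\bfu_0)$.
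\end{itemize}
The group $\{\bfn\in\Z^m:\langle\bfn,\bfu_0\rangle=0\}$ is a direct summand of $\Z^m$. Let $r$ be its rank. After a monomial change of variables we have $\bfx=(\bfy,\bfw)\in(\C^*)^r\times(\C^*)^{m-r}$ and $\bfu_0=(0,\bfv)$, where the coordinates of $\bfv$ are linearly independent over $\Q$. The cases $r=0$ and $r=m$ are allowed. Write
$$G=\sum_{\bfk\in\Z^{m-r}}G_{\bfk}(\bfy)\bfw^{\bfk},\qquad G_{\bfk}=\sum_{\bfn\in\Z^r}g(\bfn,\bfk)\bfy^{\bfn},\qquad\kappa=1+\Vert\bfk\Vert.$$
Each $G_{\bfk}$ converges on $\cT(C')$, where $C'$ is the projection of $C$ to $\R^r$. Fix $(\bfb,\bfb')\in C$ and define the \emph{degree} of $\bfy^{\bfn}$ to be the real number $\deg\bfn=-\langle\bfn,\bfb\rangle$. By Lemma~\ref{lem:cone}, after multiplying $(\bfb,\bfb')$ by a large scalar we have a constant $c_1$ such that
\begin{equation}\label{eq:support}
\Vert\bfn\Vert\leq\deg\bfn+c_1\kappa\qquad\text{whenever }g(\bfn,\bfk)\neq0.
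\end{equation}

\begin{lemma}\label{lem:bound}
There is a nonempty connected open set $V\subseteq\T^r$ with the following property. For every $\lambda>0$ there is $\delta>0$ such that every $G_{\bfk}$ extends to the box $Y_\delta=\{e^{\bfu}\omega:\ |\bfu|<\delta,\ \omega\in V\}$ and satisfies
$$|G_{\bfk}(\bfy)|\ll_\lambda\exp(-\lambda\langle\bfk,\bfv\rangle-\delta\Vert\bfk\Vert),$$
uniformly in $\bfk$ and in $\bfy\in Y_\delta$.
\end{lemma}
\begin{proof}
The points of $\cT(\bfu_0)=\T^r\times\cT(\bfv)$ across which $G$ extends form a nonempty open set. By Lemma~\ref{lem:flow} this set is invariant under the flow $(\bfy,\bfw)\mapsto(\bfy,\bfw e^{it\bfv})$, $t\in\R$. By Kronecker's theorem every orbit of the flow on $\cT(\bfv)$ is dense. Hence the set has the form $V_1\times\cT(\bfv)$. Choose a nonempty connected open set $V$ with $\overline V\subseteq V_1$.

By Lemma~\ref{lem:flow} again, $G$ extends across each point of $\overline V\times\cT(\lambda\bfv)$, and hence to a box containing this compact set. Let $2\delta$ be the radius of the box. Expand the extension as a Laurent series in $\bfw$. The coefficients are holomorphic on $Y_\delta$, and Cauchy's inequalities on the tori $\Log\bfw=\lambda\bfv+(\pm\delta,\ldots,\pm\delta)$ give the stated bound for them. Since $(t\bfb,\lambda\bfv+t\bfb')\in C$ for $t>0$, these coefficients agree with the $G_{\bfk}$ when $t$ is small and $\Log\bfy$ is near $t\bfb$. They therefore agree on the connected set $Y_\delta\cap\cT(C')$.
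\end{proof}

When $r\geq1$, we fix a nonempty open set $V_0$ with $\overline{V_0}\subseteq V$, and we fix $Q$ as in Lemma~\ref{lem:Q}. The next lemma is the key step.

\begin{lemma}\label{lem:key}
Suppose $r\geq1$ and let $\epsilon>0$. There are $\Lambda>0$ and $j_0\in\N$ such that, for every $\bfk$ and every integer $j\geq\max\{j_0,\epsilon\kappa\}$, the series $Q^jG_{\bfk}$ is a Laurent polynomial whose terms have degree at most $\Lambda j$.
\end{lemma}
\begin{proof}
In this proof implied constants may depend on $\epsilon$, but not on $j$, $\bfk$, or $\bfn$. Lemma~\ref{lem:bound}, with $\lambda|\bfv|\leq\epsilon/10$, gives $\delta_0>0$ such that
\begin{equation}\label{eq:Gk}
|G_{\bfk}(\bfy)|\ll e^{\epsilon\kappa/10}
\end{equation}
on $Y_{\delta_0}$. Choose $\delta>0$ so small that $\delta|\bfb|<\delta_0$, and that $|Q(e^{\rho\bfb}\omega)|\leq1/2$ for $\rho\in[-\delta,\delta]$ and $\omega\in\T^r\setminus V_0$. Let $M$ bound $|Q(e^{\rho\bfb}\omega)|$ for $\rho\in[-\delta,\delta]$ and all $\omega\in\T^r$. Let $q$ bound $\Vert\bfn\Vert$ and $|\deg\bfn|$ for the exponents $\bfn$ of $Q$. Now choose first $\Lambda$ and then $t>0$ with
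$$\Lambda>q,\qquad Me^{-\delta\Lambda/2}\leq\frac12,\qquad t\leq\frac\delta2,\qquad t\Lambda\leq\frac1{10},\qquad t|\bfb'|\leq\frac{\epsilon}{10}.$$
Since $G$ converges absolutely over $(t\bfb,t\bfb')$, the bound \eqref{eq:Gk} also holds on $\cT(t\bfb)$.

Let $\chi:\T^r\to[0,1]$ be smooth, supported in $V$, and equal to $1$ on $V_0$. Consider the cycle
$$\Gamma:\ \omega\longmapsto e^{(t-\delta\chi(\omega))\bfb}\omega,\qquad\omega\in\T^r.$$
Scaling $\chi$ down to $0$ deforms $\Gamma$ to $\cT(t\bfb)$ inside $\cT(C')\cup Y_{\delta_0}$, where $G_{\bfk}$ is holomorphic. By Stokes' theorem, the coefficient of $\bfy^{\bfn}$ in $Q^jG_{\bfk}$ is
$$\beta=\frac1{(2\pi i)^r}\int_\Gamma Q(\bfy)^jG_{\bfk}(\bfy)\bfy^{-\bfn}\,\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_r}{y_r}.$$
Suppose that
\begin{equation}\label{eq:window}
j\geq\epsilon\kappa\qquad\text{and}\qquad\Lambda j<\deg\bfn\leq\Lambda(j+2).
\end{equation}
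On $\Gamma$ we have $|\bfy^{-\bfn}|=e^{(t-\delta\chi)\deg\bfn}$. Hence $|Q^j\bfy^{-\bfn}|$ is at most $2^{-j}e^{(j+2)/10}$ when $\omega\notin V_0$, and at most $M^je^{-\delta\Lambda j/2}\leq2^{-j}$ when $\omega\in V_0$. Together with \eqref{eq:Gk}, this gives
$$|\beta|\ll(e^{1/5}/2)^j\leq(2/3)^j.$$

On the other hand, $\beta$ is a sum of $O(j^r)$ products of a coefficient of $Q^j$ with a coefficient $g(\bfn',\bfk)$. By \eqref{eq:support} and \eqref{eq:window}, the nonzero products have $\Vert(\bfn',\bfk)\Vert=O(j)$. So $\den(\beta)\leq e^{o(j)}$. For $\sigma$ as in Lemma~\ref{lem:Q}(b), the coefficients of $\sigma(Q)^j$ have modulus at most $1$, so $|\sigma(\beta)|\leq e^{o(j)}$. The norm from $K'$ to $\Q$ of the algebraic integer $\den(\beta)\beta$ thus has modulus at most $(2/3)^{2j}e^{o(j)}$. It follows that there is $j_0$ such that $\beta=0$ whenever $j\geq j_0$ and \eqref{eq:window} holds.

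Now fix $\bfk$. For $j\geq\max\{j_0,\epsilon\kappa\}$ write $Q^jG_{\bfk}=S_j+E_j$, where $S_j$ is the sum of the terms of degree at most $\Lambda j$. This is a finite sum by \eqref{eq:support}. We have shown that every term of $E_j$ has degree greater than $\Lambda(j+2)$. Since $\Lambda>q$, the terms of $QS_j$ have degree at most $\Lambda(j+1)$, while those of $QE_j$ have degree greater than $\Lambda(j+1)$. Hence $E_{j+1}=QE_j$. For every $l\in\N$, therefore, all terms of $Q^lE_j$ have degree greater than $\Lambda(j+l)$.

Suppose that $E_j\neq0$. Its part of lowest degree is a nonzero Laurent polynomial, say of degree $d$. Multiplying the parts of lowest degree shows that $Q^lE_j$ has a term of degree at most $d+ql$. This is a contradiction for large $l$.
\end{proof}

\begin{lemma}\label{lem:form}
There are a Laurent polynomial $R=\prod_{i=1}^{\ell}(1-\bfy^{\bfn_i})$ with $\ell\geq0$ and all $\bfn_i\neq0$, integers $e_{\bfk}\geq0$, and constants $c_2,\eta>0$ such that:
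\begin{itemize}
\item[(a)] $e_{\bfk}=o(\kappa)$ as $\kappa\to\infty$;
\item[(b)] $A_{\bfk}:=R^{e_{\bfk}}G_{\bfk}$ is a Laurent polynomial over $K$ whose exponents satisfy $\Vert\bfn\Vert\leq c_2\kappa$;
\item[(c)] each coefficient of $A_{\bfk}$ is a $\Z$-linear combination of numbers $g(\bfn,\bfk)$ with $\Vert\bfn\Vert=O(\kappa)$, in which the moduli of the multipliers have sum at most $e^{o(\kappa)}$;
\item[(d)] $\langle\bfk,\bfv\rangle\leq-\eta\Vert\bfk\Vert$ for all but finitely many $\bfk$ with $G_{\bfk}\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
If $r=0$, then (a)--(c) hold with $R=1$ and $e_{\bfk}=0$. Suppose that $r\geq1$. By Lemma~\ref{lem:key}, each $G_{\bfk}$ is a rational function.

The open cone $C'$ contains a basis $\bfb_1,\ldots,\bfb_r$ of $\Z^r$. Indeed, we may complete a primitive vector $\bfb_1\in C'$ to a basis and add large multiples of $\bfb_1$ to the other vectors. By Lemma~\ref{lem:cone}, each form $-\langle\bfn,\bfb_i\rangle$ is bounded below on the exponents of $G_{\bfk}$. So after a monomial change of variables $G_{\bfk}$ is a monomial times a small power series. By Theorem~\ref{thm:den}, every irreducible factor of its denominator in $\C[\bfy^{\pm1}]$ defines a torsion hypersurface.

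Choose $R$ to be divisible by the product, with multiplicities, of all irreducible factors of $Q$ that define torsion hypersurfaces. Then $R^jG_{\bfk}$ is a Laurent polynomial whenever $Q^jG_{\bfk}$ is one. Let $e_{\bfk}$ be the least $j\geq0$ for which $R^jG_{\bfk}$ is a Laurent polynomial. Since $\epsilon$ is arbitrary in Lemma~\ref{lem:key}, we obtain (a).

Apply that lemma with $\epsilon=1$ and $j=j_0+\kappa$. By \eqref{eq:support}, the exponents of $Q^jG_{\bfk}$ have norm $O(\kappa)$, and hence so do those of $Q^jA_{\bfk}=R^{e_{\bfk}}Q^jG_{\bfk}$. The Newton polytope of a product is the sum of the Newton polytopes of the factors, and this gives (b). The coefficients of $R^{e_{\bfk}}$ are integers whose moduli have sum at most $2^{\ell e_{\bfk}}$, and this gives (c).

We prove (d) for all $r\geq0$. Suppose that $G_{\bfk}\neq0$. By (b) and (c), the coefficients of $A_{\bfk}$ have a common denominator $d\leq e^{o(\kappa)}$, and every conjugate of $A_{\bfk}$ is bounded by $e^{o(\kappa)}$ on $\T^r$. Lemma~\ref{lem:bound} with $\lambda=1$ gives
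$$\log|A_{\bfk}|\leq-\langle\bfk,\bfv\rangle-\delta\Vert\bfk\Vert+o(\kappa)\qquad\text{on }V.$$
The product of $\sigma(dA_{\bfk})$ over the embeddings $\sigma$ of $K$ is a nonzero Laurent polynomial with integer coefficients, so its Mahler measure is at least $1$. If $\mu$ is the Haar probability measure on $\T^r$, we get
$$0\leq\sum_\sigma\int_{\T^r}\log|\sigma(dA_{\bfk})|\,d\mu\leq\mu(V)\bigl(-\langle\bfk,\bfv\rangle-\delta\Vert\bfk\Vert\bigr)+o(\kappa).$$
Thus (d) holds with $\eta=\delta/2$.
\end{proof}

\begin{proposition}\label{prop:local}
In the setting $(\ast)$, there is a ball $B$ centred at $\bfu_0$ with the following properties.
\begin{itemize}
\item[(a)] The series $\widetilde G=\sum_{\bfk}A_{\bfk}(\bfy)R(\bfy)^{-e_{\bfk}}\bfw^{\bfk}$ converges locally uniformly on $\cT(B)\setminus\{R=0\}$, and it agrees with $G$ over $B\cap C$. If $\bfu_0=0$, then $G$ is rational.
\item[(b)] If $\bfu\in B$ lies on no wall of $\{R=0\}$, then the Laurent expansion of $\widetilde G$ on $\cT(\bfu)$ is small.
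\item[(c)] Let $H$ be a component of $\{R=0\}$ and let $p\in\N_0$. Then $\widetilde G$ has at most a pole of order $p$ along $H$ if and only if the same is true of every $G_{\bfk}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $B$ have radius $\rho=\eta/(2c_2+2)$. On a compact subset of $\cT(B)\setminus\{R=0\}$, Lemma~\ref{lem:form} bounds the term of index $\bfk$ by
$$\exp\bigl(c_2\rho\kappa+\rho\Vert\bfk\Vert-\eta\Vert\bfk\Vert+o(\kappa)\bigr)=\exp\bigl(-\eta\kappa/2+o(\kappa)\bigr).$$
This proves convergence, and over $C$ the series is a regrouping of $G$. If $\bfu_0=0$, then $r=m$ and there is only one term. This proves (a).

For (b), write $R$ as $\pm1$ times a monomial times $\prod_i(1-\bfy^{\bfn_i'})$, where $\bfn_i'=\pm\bfn_i$ and $|\bfy^{\bfn_i'}|<1$ on $\cT(\bfu)$. Expand each of the $\ell j$ factors of $R^{-j}$ in a geometric series. The $\bfn_i'$ lie in an open half-space, so there is $c_3\in\N$ such that the coefficient of $\bfy^{\bfn}$ in $R^{-j}$ is an integer of modulus at most
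$$\binom{c_3(\Vert\bfn\Vert+j)+\ell j}{\ell j}.$$
This is $e^{o(N)}$ when $\Vert\bfn\Vert=O(N)$ and $j=o(N)$. By Lemma~\ref{lem:form}(a)--(c), each coefficient of $\widetilde G$ whose index has norm at most $N$ is therefore a $\Z$-linear combination of coefficients of $G$ whose indices have norm $O(N)$, and the moduli of the multipliers have sum at most $e^{o(N)}$. This bounds both the conjugates and the common denominator, which proves (b).

For (c), multiply the series by $(\bfy^{\bfn}-\zeta)^p$, where $H=\{\bfy^{\bfn}=\zeta\}$. If all the terms become holomorphic near a general point of $H$, then so does the sum, by the maximum principle. The converse follows from Cauchy's formula for the coefficient of $\bfw^{\bfk}$, integrating over $\cT(\bfv)$.
\end{proof}

The next lemma is needed only for part (d) of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:growth}
In the setting $(\ast)$, suppose that $r=1$ and $|g(n,\bfk)|\ll(\kappa+|n|)^\alpha$. Then $\widetilde G$ has only poles, of order at most $\alpha+1$, and the expansions in Proposition~\ref{prop:local}(b) satisfy the same bound.
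\end{lemma}
\begin{proof}
Replacing $y$ by $1/y$ if necessary, we may assume that the $G_{\bfk}$ converge for $0<|y|<1$. Choose $M\in\N$ such that all zeros of $R$ are $M$-th roots of unity. By partial fractions and Lemma~\ref{lem:form}, $G_{\bfk}$ is the sum of a Laurent polynomial with exponents $O(\kappa)$ and a series $\sum_{n\geq0}p_{\bfk}(n)y^n$, where $p_{\bfk}$ is a polynomial on each residue class modulo $M$. Thus $g(n,\bfk)=p_{\bfk}(n)$ for $n>c_4\kappa$, with $c_4$ a constant. So these polynomials have degree at most $\alpha$, and the poles of $G_{\bfk}$ in $\C^*$ have order at most $\alpha+1$. Proposition~\ref{prop:local}(c) gives the first assertion.

In each residue class, interpolate $p_{\bfk}$ at $\lfloor\alpha\rfloor+1$ integers that exceed $c_4\kappa$, have size $O(\kappa)$, and are spaced $M\kappa$ apart. Lagrange's formula gives $|p_{\bfk}(n)|\ll\kappa^\alpha(1+|n|/\kappa)^\alpha$ for all $n\in\Z$. The expansion of $\widetilde G$ on the side $|y|>1$ has coefficients $g(n,\bfk)-p_{\bfk}(n)$, and the second assertion follows.
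\end{proof}

We turn to the global argument. Let $U\subseteq\R^m$ be open and convex. A \emph{tame function over $U$} is a holomorphic function on $\cT(U)\setminus Z$, where $Z$ is a family of torsion hypersurfaces that is locally finite in $\cT(U)$. By Theorem~\ref{thm:scv}(a) we may, and always will, choose $Z$ so that each member $H$ meets $\cT(U)$ and the function is singular at every point of $H\cap\cT(U)$. Only finitely many members have a wall that meets a given compact subset of $U$. The complement of a hypersurface in a domain is connected, so two tame functions over $U$ that agree on a nonempty open set are equal and have the same family $Z$.

\begin{lemma}\label{lem:convex}
Let $U_1$ and $U_2$ be open convex sets that intersect. Two tame functions over $U_1$ and $U_2$ that agree over $U_1\cap U_2$ are restrictions of a tame function over $\conv(U_1\cup U_2)$.
\end{lemma}
\begin{proof}
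Exhaust each $U_i$ by an increasing sequence of relatively compact open convex sets $U_{i,\nu}$, with $U_{1,1}\cap U_{2,1}\neq\emptyset$. Over the connected set $U_{1,\nu}\cup U_{2,\nu}$ we have a function that is holomorphic off finitely many torsion hypersurfaces. By Theorem~\ref{thm:scv}(b) it extends to a tame function over the convex hull. These extensions are compatible by uniqueness, and the hulls exhaust $\conv(U_1\cup U_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
The series $F$ is small and converges in the unit polydisc. Let $\Omega$ be the union of all open convex sets containing $\R_{<0}^m$ over which $F$ extends to a tame function. By Lemma~\ref{lem:convex}, any two such sets lie in a third. So $\Omega$ is convex and $F$ is tame over $\Omega$, with a family $Z$. The same lemma gives the following maximality property:
\begin{itemize}
\item[(M)] if $U$ is an open convex set meeting $\Omega$, and some tame function over $U$ agrees with $F$ on a nonempty open set, then $U\subseteq\Omega$.
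\end{itemize}
Call $\bfu\in\Omega$ \emph{regular} if it lies on no wall of $Z$. In that case let $F_{\bfu}$ be the Laurent expansion of $F$ on $\cT(\bfu)$. It is locally constant in $\bfu$, and $\bfu\in C(F_{\bfu})$.

\smallskip
\emph{Step 1: every $F_{\bfu}$ is small.} Let $S$ be the set of points of $\Omega$ having a neighbourhood in which $F_{\bfu}$ is small for all regular $\bfu$. This set is open and contains $\R_{<0}^m$. Let $\bfu_0\in\Omega\cap\overline S$, and take a ball in $\Omega$ centred at $\bfu_0$ that meets only the walls through $\bfu_0$. These walls cut the ball into finitely many convex pieces, each having $\bfu_0$ in its closure. One piece meets $S$, so the expansion $G$ of $F$ over this piece is small.

We have $G=F$ over $C(G)\cap\Omega$, so $G$ extends across every point of $\cT(\bfu_0)\setminus Z$. Thus $(\ast)$ holds, and $F=\widetilde G$ over a neighbourhood of $\bfu_0$. By Proposition~\ref{prop:local}(b) and local constancy, $\bfu_0\in S$. Since $\Omega$ is connected, $S=\Omega$.

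\smallskip
\emph{Step 2: $\Omega$ is a cone.} For regular $\bfu$, the set $C(F_{\bfu})$ is a cone by Step~1 and Lemma~\ref{lem:cone}, and it lies in $\Omega$ by (M). Regular points are dense, so $\lambda\Omega\subseteq\overline\Omega$ for every $\lambda>0$. As $\Omega$ is open and convex, it follows that $\lambda\Omega\subseteq\Omega$.

\smallskip
\emph{Step 3: $F$ cannot be continued along a path in $(\C^*)^m$ that starts in $\cT(\Omega)\setminus Z$ and leaves this set.} Suppose otherwise. Let $\bfa$ be the first point of the path outside $\cT(\Omega)\setminus Z$, and write $\bfa=e^{\bfu_0}\omega$ with $\omega\in\T^m$. The continuation at $\bfa$ is holomorphic on a box $e^BV$ over $\bfu_0$, where $V=\{\omega e^{i\bfz}:\ \bfz\in\R^m,\ |\bfz|<\delta\}$. The part of this box in $\cT(\Omega)\setminus Z$ is connected, so the continuation agrees with $F$ on all of that part. Hence the box contains no point of $Z\cap\cT(\Omega)$. In particular $\bfu_0\in\partial\Omega$.

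Suppose that the wall of a member $\{\bfx^{\bfn}=\zeta\}$ of $Z$ contains a point $\bfu\in B\cap\Omega$. This member contains a point $e^{\bfu}\omega e^{i\bfz}$ with $\bfz\in\R^m$ and $|\bfz|\leq\pi/\Vert\bfn\Vert$. Therefore $\Vert\bfn\Vert\leq\pi/\delta$, and only finitely many distinct walls meet $B\cap\Omega$. After shrinking $B$ we may assume that all of them contain $\bfu_0$.

A component of the complement of these walls in $B\cap\Omega$ is convex and has $\bfu_0$ in its closure. The expansion $G$ of $F$ over this component is small by Step~1. It extends across $\bfa$, because it agrees with the continuation on an open subset of the connected set $e^BV\cap\cT(C(G))$. Proposition~\ref{prop:local}(a) now gives a tame function over a ball about $\bfu_0$ that agrees with $F$ on an open set. By (M) we get $\bfu_0\in\Omega$, a contradiction.

\smallskip
\emph{Step 4: the coordinate hyperplanes.} Since $\Omega+\R_{\leq0}^m=\Omega$, we have $D_\Omega\cap(\C^*)^m=\cT(\Omega)$. The walls of $Z$ miss $\R_{<0}^m$, so every member can be written as $\{\bfx^{\bfn}=\zeta\}$ with $\bfn\in\N_0^m$. We regard it as a hypersurface of $\C^m$. If it meets the polydisc $\{|x_i|<e^{u_i}\}$, where $\bfu\in\Omega$, then $\langle\bfn,\bfu\rangle>0$, and so its wall meets the segment from $(-1,\ldots,-1)$ to $\bfu$. This happens for only finitely many members. Hence $(\Omega,Z)$ is admissible.

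In each of these polydiscs, apply Theorem~\ref{thm:scv}(a) to $Z\cup\{x_1\cdots x_m=0\}$. The coordinate hyperplanes pass through $0$, where $F$ is holomorphic, so they are removable. Thus $F$ is holomorphic on $D_\Omega\setminus Z$.

Finally, suppose that $F$ continues along a path from $0$ that first leaves $D_\Omega\setminus Z$ at a point $\bfa\in\C^m$. Let $\Delta$ be a polydisc about $\bfa$ on which the continuation is holomorphic. The set $\Delta\cap(\C^*)^m$ is connected, so by Step~3 it lies in $\cT(\Omega)\setminus Z$. It contains a point $\bfx$ with $|x_i|>|a_i|$ for all $i$. Hence $\bfa\in D_\Omega$, and so $\bfa$ lies on a member $H$ of $Z$. But $H\cap(\C^*)^m$ is dense in $H$ and therefore meets $\Delta$. This contradiction proves (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)--(d)]
By Step~1, every $\bfu_0\in\Omega$ has a neighbourhood over which $F=\widetilde G$, where $G$ satisfies $(\ast)$ and may be taken to be the expansion of $F$ over any of the adjacent pieces.

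If $\Omega=\R^m$, we take $\bfu_0=0$, and $F$ is rational by Proposition~\ref{prop:local}(a). Otherwise $0\in\partial\Omega$, and so $\T^m\subseteq\partial D_\Omega$. This proves (b).

Let $H$ be a member of $Z$, and take $\bfu_0\in\Omega$ on its wall. By Proposition~\ref{prop:local}(c), some $G_{\bfk}$ has a pole along $H$. Since $G_{\bfk}\in K(\bfy)$, it has a pole along every conjugate of $H$ over $K$. By the same proposition, $F$ is singular along these conjugates. This proves (c).

The points at which $r\geq2$ lie in countably many subspaces of codimension two. So we can reach every component of the set of regular points from $\R_{<0}^m$ by a segment that crosses finitely many walls, each at a point with $r=1$. Under the hypothesis of (d), applying Lemma~\ref{lem:growth} at each crossing shows that every $F_{\bfu}$ has coefficients $O((1+\Vert\bfn\Vert)^\alpha)$. Every wall contains a point of $\Omega$ with $r=1$. Over such a point the same lemma shows that $F$ has poles of order at most $\alpha+1$. By Theorem~\ref{thm:scv}(a), this bound holds along the whole of each member of $Z$, which proves (d).
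\end{proof}

\section{Proof of Theorem~\ref{thm:converse}}\label{sec:converse}

Since $Z$ is Galois stable, it is the union of the zero sets of pairwise coprime polynomials $P_j=\Phi_{\ell_j}(\bfx^{\bfn_j})$, $j=1,2,\ldots$, where $\Phi_\ell$ is the $\ell$-th cyclotomic polynomial. The list may be finite or empty. We have $P_j(0)=\pm1$, so $1/P_j\in\Z[[\bfx]]$. If $\Omega=\R^m$, then the list is finite because every member of $Z$ meets $\T^m$, and we take $F=\prod_j1/P_j$.

Now let $\Omega\neq\R^m$. The set
$$\Sigma=\{\xi\in\R_{\geq0}^m:\ \xi_1+\cdots+\xi_m=1,\ \langle\xi,\bfu\rangle\leq0\text{ for all }\bfu\in\Omega\}$$
is nonempty and compact. By the separation theorem, $\varphi(\bfu)=\max_{\xi\in\Sigma}\langle\xi,\bfu\rangle$ is negative on $\Omega$ and zero on $\partial\Omega$. Suppose that $\bfk\in\N_0^m$ tends to infinity and that $\bfk/\Vert\bfk\Vert$ approaches $\Sigma$. Then $\bfx^{\bfk}\to0$ exponentially in $\Vert\bfk\Vert$, uniformly on compact subsets of $D_\Omega$.

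We first produce the singularities along $Z$. By local finiteness, there are compact sets $L_j\subseteq D_\Omega$ such that $P_j$ has no zero on $L_j$ and, if the list is infinite, every compact subset of $D_\Omega$ lies in all but finitely many $L_j$. Choose $\bfk_j\in\N_0^m$ with $\Vert\bfk_j\Vert\geq j$ and $|\bfx^{\bfk_j}/P_j|\leq2^{-j}$ on $L_j$. Then
$$F_0=\sum_j\frac{\bfx^{\bfk_j}}{P_j}\in\Z[[\bfx]]$$
is meromorphic on $D_\Omega$, and its polar set is exactly $Z\cap D_\Omega$.

Next we produce the natural boundary. Choose nonzero vectors $\bfl_1,\bfl_2,\ldots\in\N_0^m$ with $\Vert\bfl_{i+1}\Vert\geq2\Vert\bfl_i\Vert$. We choose them in consecutive finite blocks $I_1,I_2,\ldots$ such that $\{\bfl_i/\Vert\bfl_i\Vert:\ i\in I_j\}$ is within Hausdorff distance $1/j$ of $\Sigma$. For $E\subseteq\N$, put
$$F_E=F_0+\sum_{j\in E}\sum_{i\in I_j}\bfx^{\bfl_i}.$$
This series has integer coefficients and is meromorphic on $D_\Omega$ with the same poles as $F_0$. In particular it converges in the unit polydisc. Let $(\Omega_E,Z_E)$ be the pair given by Theorem~\ref{thm:main}. Then $\Omega_E\supseteq\Omega$, and it suffices to find $E$ with $\Omega_E=\Omega$.

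Suppose that there is no such $E$. Then every $\Omega_E$ contains a point of a fixed countable dense subset of $\partial\Omega$, so some $\bfu\in\partial\Omega$ lies in $\Omega_E$ for uncountably many $E$. Two of these sets, say $E$ and $E'$, have infinite symmetric difference. Pick $\bfa\in\cT(\bfu)$ outside $Z_E\cup Z_{E'}$. The series
$$(F_E-F_{E'})(t\bfa)=\sum_{j\in E\triangle E'}\sum_{i\in I_j}\pm\bfa^{\bfl_i}t^{\Vert\bfl_i\Vert}$$
has radius of convergence $e^{-\varphi(\bfu)}=1$ and continues across $t=1$. This contradicts Hadamard's gap theorem. \qed

\end{document}
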